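\documentclass[11pt]{amsart}
\usepackage{amssymb}
\renewcommand{\o}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\renewcommand{\S}{\Sigma}
\newcommand{\D}{\Delta}
\newcommand{\SG}{{\mathcal{G}}}
\newcommand{\SH}{{\mathcal{H}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\bd}{\partial}
\newcommand{\x}{\times}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\title{Codimension one symplectic foliations without singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\renewcommand{\theenumi}{\roman{enumi}}

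\begin{abstract}
 We construct closed symplectic $4$-manifolds with arbitrary
 fundamental group that are foliated by symplectic surfaces, with no
 singular points. The simply connected ones are not fibrations. We
 deduce that every closed oriented $4$-manifold carries a taut
 foliation after connected sum with projective planes.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

Holomorphic foliations without singularities are rare. On compact
complex surfaces they were classified by Brunella \cite{Br97}, and on
a simply connected surface the only ones are the rulings. Calvo,
Mu\~noz and Presas \cite{CMP01} carried the theory of codimension one
holomorphic foliations over to symplectic manifolds, and built
examples on every closed one by asymptotically holomorphic methods.
Their foliations are singular, as are the pencils of Donaldson
\cite{Do99} which they generalize.

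In this work we ask whether the absence of singularities restricts
the topology of a symplectic manifold as it does that of a complex
surface. We use the following terminology.

\begin{definition} \label{def:regular}
 A regular symplectic foliation on a symplectic manifold $(M,\o)$ is
 a smooth foliation of real codimension two, with no singular points,
 whose leaves are symplectic submanifolds. A smooth foliation of a
 $4$-manifold by oriented surfaces, with no singular points, is taut
 if some closed $2$-form is positive on its leaves.
\end{definition}

Integrability is meant here in the real sense of Frobenius. See
remark \ref{rem:transverse} for the comparison with \cite{CMP01}.

The standard examples in dimension four are the symplectic surface
bundles and flat bundles over surfaces \cite{Th76,KM05}. Apart from
the sphere bundles over $S^2$, they all have infinite fundamental
group. Dimension three suggests that this should always be so. By the
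theorem of Novikov \cite{No65}, a closed $3$-manifold with a taut
foliation by non-spherical leaves has infinite fundamental group, and
the fundamental groups of the leaves inject in it. Kronheimer
\cite{Kr99} and Scorpan \cite{Sc03} proposed to develop a theory of
taut foliations in dimension four. The known general existence
theorems, those of Thurston \cite{Th74b} and Scorpan \cite{Sc03}, do
not give taut foliations. As far as we know, no taut foliation other
than a sphere bundle had been found on a closed simply connected
$4$-manifold.

We show that the fundamental group is not restricted at all.

\begin{theorem}\label{thm:main}
 Let $X$ be a closed connected oriented smooth $4$-manifold. Then
 there are a closed symplectic $4$-manifold $M$, a regular symplectic
 foliation on $M$ having leaves of positive genus, and a map $M\to X$
 of degree one which induces an isomorphism of fundamental groups.
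\end{theorem}

So every finitely presented group occurs. Taking $X=S^4$ gives a
simply connected symplectic $4$-manifold with a regular symplectic
foliation that is not a fibration. The theorems of Brunella and
Novikov just quoted therefore have no symplectic counterpart in
dimension four. If we ask only for tautness, we can also prescribe
the manifold up to stabilization.

\begin{theorem}\label{thm:taut}
 For every closed connected oriented smooth $4$-manifold $X$ there
 are integers $a,b\geq 0$ such that $X\,\#\,a\CP^2\,\#\,b\bCP^2$ admits
 a taut foliation.
\end{theorem}

Symplectic $4$-manifolds with prescribed fundamental group are due to
Gompf \cite{Go95}, and maps of positive degree from symplectic
manifolds to Fine and Panov \cite{FP21}. The point of theorem
\ref{thm:main} is the foliation. Gompf kills loops by summing with a
rational elliptic surface, whose fibration has twelve singular
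points, and our main task is to find a substitute with none.

The new ingredient is a foliated symplectic round handle. It turns a
boundary which is a non-trivial circle bundle into one which fibers
over the circle, transversely to the leaves, and such a boundary can
be capped by a flat bundle. Round handles go back to Asimov
\cite{As75}, and symplectic ones without a foliation appear in
\cite{Ad14}. The effect on the boundary is the binding sum of
\cite{We13}, and the capping follows Eliashberg \cite{El04}. We also
borrow two devices from the theory of Lefschetz fibrations: twisted
fiber sums \cite{OS00}, and the exchange of singular fibers for
commutators \cite{EKKOS}.

The paper is organized as follows. Section \ref{sec:flat} collects
what we need on flat bundles and symplectic sums. In section
\ref{sec:handles} we introduce the handle and use it to build a closed
model, whose fundamental group is studied in section \ref{sec:group}.
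Theorem \ref{thm:main} is proved in section \ref{sec:existence}.
Section \ref{sec:examples} gives examples and the proof of theorem
\ref{thm:taut}.

\section{Flat bundles and symplectic sums} \label{sec:flat}

Surfaces are compact, connected and oriented unless they are leaves or
open discs, and their diffeomorphisms preserve the orientation. We
write $\Mod(R)$ for the mapping class group of $R$ relative to its
boundary, and $t_a$ for the Dehn twist along a simple closed curve
$a$. If a based loop $w$ crosses $a$ exactly once, then
\begin{equation}
 w^{-1}t_a(w) \text{ is conjugate to } a^{\pm1}. \label{eqn:twist}
\end{equation}

\subsection{Flat bundles}

We use three classical facts. The group $\Mod(R)$ is finitely
generated, and it is perfect if $R$ has genus at least three
\cite[chapters 4 and 5]{FM12}. The identity component of the group of
compactly supported smooth diffeomorphisms of the interior of $R$ is
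perfect \cite{Th74a}. The group of compactly supported diffeomorphisms
of an open disc is contractible \cite{Sm59}.

\begin{lemma} \label{lem:flat}
\begin{enumerate}
 \item Let $A$ be a compactly supported vector field on an open disc
 $D$. Let $\S''$ be a surface of large enough genus with one boundary
 component, and let $(m,\psi)\in[0,5]\x \R/2\pi\mathbb{Z}$ be
 coordinates on a collar of $\bd\S''=\{m=0\}$. Then $\S''\x D$ has a
 foliation transverse to the discs, which is horizontal outside a
 compact set and is spanned by $\bd_m$ and $\bd_\psi+A$ over the
 collar.
 \item Let $S$ be a closed surface of genus at least three, $\D\subset
 S$ a closed disc, and $h$ a diffeomorphism with compact support in
 $S-\D$. Then there is a flat $S$-bundle over a surface $\S'$ with one
 boundary component, with holonomy $h$ along $\bd\S'$, whose holonomy
 group is supported in $S-\D$ and maps onto
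 $\Mod(S-\operatorname{int}\D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write the time $2\pi$ map of $A$ as a product of commutators
of compactly supported diffeomorphisms. This defines a flat bundle
over $\S''$ with the required boundary holonomy. Since the structure
group is contractible, the given trivialization over the collar
extends to $\S''$.

For (ii), the group of compactly supported diffeomorphisms of $S-\D$
is an extension of a perfect group by a perfect group. So $h$ is a
product of commutators. We add to this product the trivial commutators
$[f_i,\operatorname{id}]$, where the $f_i$ represent generators of the
mapping class group.
\end{proof}

\subsection{Symplectic sums}

We need a relative form of the argument of Thurston \cite{Th76}.

\begin{lemma} \label{lem:thurston}
 Let $\pi:E\to R$ be a bundle of closed surfaces over a surface. Let
 $\o_0$ be a symplectic form near $\bd E$ which is positive on the
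 fibers and induces the orientation of $E$. Suppose that $[\o_0]$ is
 the restriction of a class in $H^2(E;\R)$ which is positive on the
 fiber. Let $\SH$ be a compact set of tangent planes of $E$,
 transverse to the fibers and oriented as $R$, on which $\o_0$ is
 positive near $\bd E$. Then $E$ has a symplectic form which equals
 $\o_0$ near $\bd E$ and is positive on the fibers and on $\SH$.
\end{lemma}

\begin{proof}
Take a closed form $\zeta$ in the given class which equals $\o_0$ over
a collar of $\bd R$. Cover $R$ by this collar and by discs $U_i$
disjoint from $\bd R$, and let $\rho_i$ be the functions of a
subordinate partition of unity that correspond to the discs. Over
$U_i$, the pull-back of an area form on the fiber with the right total
area is $\zeta+d\lambda_i$ for some $\lambda_i$. The form
$\eta=\zeta+d\sum\rho_i\lambda_i$ is closed, positive on the fibers,
and equal to $\o_0$ over a smaller collar.

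Let $\beta\geq0$ be a $2$-form on $R$ which vanishes exactly on a
still smaller closed collar. The form $\eta+\kappa\,\pi^*\beta$ has
square $\eta^2+2\kappa\,\eta\wedge\pi^*\beta$. Now $\beta>0$ at the
projections of the compact set where $\eta^2\leq0$, and of the compact
set of planes of $\SH$ on which $\eta\leq 0$. So any large $\kappa$
will do.
\end{proof}

Consider a symplectic $4$-manifold with a regular symplectic
foliation. A {\em product leaf\/} is a compact leaf $C$ with a
neighborhood $C\x\D$ foliated by the surfaces $C\x\{t\}$, where $\D$
is a disc. A {\em transversal\/} is a closed symplectic surface $C$
with trivial normal bundle which meets the leaves transversely and
positively. It has a neighborhood $C\x\D$ foliated by the discs
$\{z\}\x\D$, in which all the surfaces $C\x\{t\}$ are symplectic.

Let $M_1,\ldots,M_n$ be such foliated manifolds, and let $C_j\subset
M_j$ be surfaces which are all product leaves or all transversals.
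Let $f_j:C_j\to C$ be diffeomorphisms, and let $P$ be a sphere with
$n$ holes. Remove the interiors of the neighborhoods $C_j\x\D$ and
glue the complements to $C\x P$, using $f_j$ on the first factor. The
foliations extend over $C\x P$, by the surfaces $C\x\{t\}$ in the
first case and by the surfaces $\{z\}\x P$ in the second. We call the
result the {\em sum\/} of the $M_j$. It is a foliated version of the
sum of \cite{Go95}.

\begin{lemma} \label{lem:sum}
 After rescaling, the symplectic forms of the complements extend to a
 symplectic form on the sum which is positive on the leaves. Suppose
 moreover that the $C_j$ are leaves and that $S_j\subset M_j$ are
 transversals meeting $C_j\x\D$ in $\{f_j^{-1}(z)\}\x\D$. Then the
 surface formed by the punctured $S_j$ and $\{z\}\x P$ can be made
 symplectic too.
\end{lemma}

\begin{proof}
Rescale so that the $C_j$ have the same area, and enlarge $C\x P$ by
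thin collars taken from the complements. Each form extends over
$C_j\x\D$. Hence on every boundary component its class is the
pull-back of one and the same class of $C$. Apply lemma
\ref{lem:thurston} to $C\x P\to P$. For $\SH$ take the tangent planes
to $\{z\}\x P$ in the first case, and to all the leaves in the second.
\end{proof}

\section{Foliated round handles} \label{sec:handles}

This section and the next one prove the following result.

\begin{proposition} \label{prop:model}
 There is a closed symplectic $4$-manifold $Z$ with a regular
 symplectic foliation, a product leaf $\S$, and a transversal $S_0$
 meeting $\S$ at one point, with the following properties. Let $Z^o$
 be the complement of open tubular neighborhoods of $\S$ and $S_0$,
 and let $\S^o\subset\bd Z^o$ be a parallel copy of $\S$ with a disc
 removed. Then
 \begin{enumerate}
 \item the homomorphism $\pi_1(\S^o)\to\pi_1(Z^o)$ is surjective;
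 \item its kernel contains a non-separating simple closed curve.
 \end{enumerate}
\end{proposition}

We start from a surface bundle with a section of square four, remove
the section, attach two handles, and cap the boundary.

\subsection{A surface bundle with a positive section}

Fix smooth functions $\e,b:[0,\infty)\to[0,\infty)$ such that
\begin{itemize}
 \item $\e(p)=p$ near $0$, $\e>0$ on $(0,5)$, and $\e=0$ on
 $[5,\infty)$;
 \item $b=0$ on $[0,3]$, and $b=1$ on $[4,\infty)$.
\end{itemize}
Let $D=\{p<6\}\subset\C$, where we write points as
$\sqrt{2p}\,e^{i\tau}$. The vector fields
 $$
 A_\pm=\pm\e(p)\,\bd_p+(1-b(p))\,\bd_\tau
 $$
are smooth and have compact support in $D$. Lemma \ref{lem:flat}(i)
gives corresponding foliations $\SG_\pm$ on $\S''\x D$, for a surface
$\S''$ of genus at least three. We orient $\S''$ by $dm\wedge d\psi$.

The form $dp\wedge d\tau$ vanishes on $\SG_\pm$ over the collar,
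because there the leaves contain $\bd_m$. So we can choose an area
form $\o''$ on $\S''$, equal to $dm\wedge d\psi$ for $m\leq4$ and large
outside the collar, such that
\begin{equation}
 \o''+dp\wedge d\tau \text{ is positive on } \SG_\pm. \label{eqn:positive}
\end{equation}
Close up $\S''$ with the disc $\{-1\leq m\leq0\}$, whose points are
$\sqrt{2(m+1)}\,e^{i\psi}$. We get a closed surface $\hat\S$ with a
marked point $\{m=-1\}$, and we extend $\o''$ by $dm\wedge d\psi$.

Every power of the boundary twist is a product of commutators in
$\Mod(\S'')$. Therefore there is a bundle $\pi:Y\to B$ over a closed
surface, with fiber $\hat\S$, in which the marked points form a
section $\s$ with
 $$
 \s\cdot\s=4.
 $$
Fix a non-separating simple closed curve $r\subset\S''$. After adding a
handle to $B$ with monodromies $t_r$ and the identity, we may suppose
that some loop in $B$ has monodromy $t_r$. We reduce the structure
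group so that it acts by rotations on the disc $\{m\leq4\}$ and
slightly beyond. Then $N=\{m\leq4\}\subset Y$ is a disc bundle with a
circle action generated by $\bd_\psi$.

\begin{lemma} \label{lem:form}
 There is a symplectic form $\o$ on $Y$, positive on the fibers, such
 that
 \begin{enumerate}
 \item its restriction to the circle bundle $\{m=0\}$ is the pull-back
 of a positive area form of $B$;
 \item there are discs $D_1,\ldots,D_4\subset B$ with disjoint
 closures, identified with $D$, over which $Y=\hat\S\x D$ and
 $\o=\o''+dp\wedge d\tau$.
 \end{enumerate}
\end{lemma}

\begin{proof}
Choose four disjoint closed discs in $B$ and trivialize $Y$ near them.
Choose a connection form $\alpha$ for the circle action which equals
$d\psi$ near these discs. A suitable multiple of the class Poincar\'e
dual to $[\s]-4[\hat\S]$ takes the value $\int\o''$ on the fiber and
vanishes on $N$. We represent it by a closed form $\zeta$ which equals
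$d((m+1)\alpha)$ on $N$.

Cover $B$ by trivializing discs $U_i$, and write $\alpha=d\psi+\alpha_i$
over $U_i$. Let $\chi(m)$ be a cut-off function which equals $1$ on $N$
and is supported near it. The form $\o''+d(\chi\cdot(m+1)\alpha_i)$
restricts to $\o''$ on the fibers, agrees with $\zeta$ on $N$, and has
the same integral over the fiber. So it is $\zeta+d\lambda_i$ for some
$\lambda_i$ that vanishes on $N$. Put $\eta=\zeta+d\sum\rho_i\lambda_i$,
with a partition of unity in which one function equals $1$ on each of
the four discs. Then $\eta$ is positive on the fibers. It equals
$d((m+1)\alpha)$ on $N$ and $\o''$ over the four discs.

Let $\o_B$ be an area form on $B$. For large $\kappa$ the form
$\o=\eta+\kappa\,\pi^*\o_B$ is symplectic and satisfies (i). Also each
of the four discs, with the form $\kappa\,\o_B$, contains a symplectic
copy of the closure of $D$.
\end{proof}

Let $Y_0=Y-\{m<0\}$, a bundle over $B$ with fiber $\S''$. We foliate it
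by $\SG_+$ over $D_1$ and $D_3$, by $\SG_-$ over $D_2$ and $D_4$, and by
the fibers elsewhere. This foliation is smooth, and it is symplectic
by \eqref{eqn:positive}.

\subsection{The handle}

Let $\gamma:\R\to\R$ be a smooth even convex function with
$\gamma(q)=|q|+2$ for $|q|\geq1$ and $\gamma'(q)>0$ for $q>0$. Then
$2\leq\gamma(q)<3$ for $|q|<1$. The handle is
 $$
 H=\{(\sqrt{2p}\,e^{i\theta},q,\phi)\in\C\x(-2,2)\x\R/2\pi\mathbb{Z}
 \,\,\big|\,\,p\leq\gamma(q)\},
 $$
with the symplectic form $\o=dp\wedge d\theta+dq\wedge d\phi$. We
foliate it by the planes spanned by $\bd_q$ and
 $$
 A=\bd_\phi+\e(p)\,\bd_p-\operatorname{sign}(q)\,b(p)\,\bd_\theta.
 $$
The field $A$ is smooth, since $b(p)=0$ on the part of $H$ where
$|q|<1$. We have $[\bd_q,A]=0$ and $\o(\bd_q,A)=1$. So this is a regular
symplectic foliation.

The formulas
\begin{equation}
 \pm q=m+p-2,\qquad \pm\phi=\psi,\qquad \theta=\tau-\psi
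 \label{eqn:glue}
\end{equation}
define a diffeomorphism from the end $\{1<\pm q<2\}$ of $H$ onto the
region $\{m\geq0,\ 3<m+p<4\}$ of $\S''\x D$. It is smooth along $p=0$,
as it acts on the factor $\C$ by a rotation of angle $\psi$.
Substituting gives
 $$
 dp\wedge d\theta+dq\wedge d\phi=dp\wedge d\tau+dm\wedge d\psi,
 $$
\begin{equation}
 \pm\bd_q=\bd_m,\qquad \pm A=\bd_\psi+A_\pm\mp\e\,\bd_m.
 \label{eqn:fields}
\end{equation}
Hence \eqref{eqn:glue} is symplectic and takes the oriented foliation
of $H$ to $\SG_\pm$.

Remove from $Y_0$ the set $\{m+p\leq3\}$ over each $D_j$. Using
\eqref{eqn:glue}, glue one copy of $H$ with its positive end over
$D_1$ and its negative end over $D_2$. Glue a second copy in the same
way over $D_3$ and $D_4$. We obtain a compact symplectic manifold $W$
with a regular symplectic foliation.

Let $B_0$ be the complement in $B$ of the four discs $\{p<3\}$. The
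boundary $V=\bd W$ consists of the circle bundle $\{m=0\}$ over $B_0$,
together with the hypersurfaces $\{p=\gamma(q)\}$ of the two handles.

\begin{lemma} \label{lem:boundary}
 The foliation is transverse to $V$. There is a fibration
 $\Theta:V\to S^1$ whose fibers are connected symplectic surfaces
 meeting the leaves transversely and positively. Over $B_0$, the map
 $(\pi,\Theta)$ is a trivialization of the circle bundle.
\end{lemma}

\begin{proof}
Along $\{m=0\}$ the field $\bd_m$ is transverse to $V$. On a handle,
the derivatives of $p-\gamma(q)$ along $\bd_q$ and $A$ are $-\gamma'$
and $\e$, and $\e>0$ on $V\cap H$, where $2\leq p<4$. This proves the
first claim.

The leaves cut $V$ along the orbits of the vector field $U$ given by
 $$
 U=\gamma'(q)A+\e\,\bd_q \ \text{ on the handles},\qquad
 U=\bd_\psi+A_\pm \ \text{ over } D_j\cap B_0,
 $$
and by $U=\bd_\psi$ elsewhere. These expressions agree on the overlaps
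by \eqref{eqn:fields}. Define
\begin{equation}
 \Theta=q-\theta \ \text{ on the handles},\qquad
 \Theta=\pm(p-2)+\psi-\tau \ \text{ over } D_j\cap B_0.
 \label{eqn:theta}
\end{equation}
These agree by \eqref{eqn:glue}. Over $D_j\cap B_0$, the section
$\{\Theta=0\}$ of the circle bundle has degree one in the
trivialization over $D_j$. It therefore extends over $D_j$ to a section
of the normal bundle of $\s$ with a single positive zero. Since
$\s\cdot\s=4$, these four local sections extend to $B$ with no further
zeros. So $\Theta$ extends to a trivialization of the circle bundle
over $B_0$ with $d\Theta(\bd_\psi)=1$. We find
 $$
 d\Theta(U)=\e+|\gamma'|\,b \ \text{ on the handles},\qquad
 d\Theta(U)=\e+b \ \text{ over } D_j\cap B_0,
 $$
and $d\Theta(U)=1$ elsewhere. All three are positive. Thus $\Theta$ is a
fibration, and its fibers are transverse to the leaves.

A fiber consists of a section over $B_0$ and one annulus in each
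handle, so it is connected. On the section, $\o$ is an area form by
lemma \ref{lem:form}(i). On the annuli it equals $dq\wedge d\phi$. So
the fiber is symplectic. Its intersection with the leaves is positive
away from the $D_j$, where they are a section and the fibers of $Y$.
By connectedness it is positive everywhere.
\end{proof}

\subsection{The cap}

Let $S=\Theta^{-1}(0)$. It has genus $g(B)+2\geq3$, and we regard
$B_0$ as a subsurface of $S$. Let $h:S\to S$ be the first return map of
$U$. Choose a closed disc $\D\subset B$ disjoint from the closures of
the $D_j$. Then $h$ is the identity near $\D$. Let $E\to\S'$ be the
flat bundle given by lemma \ref{lem:flat}(ii).

The foliations of $W$ and $E$ are transverse to the boundaries, and
both induce there the suspension of $h$. Gluing along collars tangent
to the leaves, we get a closed manifold
 $$
 Z=W\cup_V E
 $$
with a foliation by oriented surfaces.

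The holonomy group of $E$ contains representatives of all Dehn twists
of $S-\D$, so $H_1(S;\R)$ has no coinvariants. Hence
$H_1(E;\R)=H_1(\S';\R)$, and the map $H_1(V;\R)\to H_1(E;\R)$ vanishes.
By Poincar\'e duality this map is the coboundary $H^2(V;\R)\to
H^3(E,V;\R)$. So the class of $\o|_V$ extends to $E$.

Enlarge $E$ by a thin collar of $V$ in $W$, tangent to the leaves. By
lemma \ref{lem:boundary} we can apply lemma \ref{lem:thurston}, with
$\SH$ the set of tangent planes to the leaves. It extends $\o$ to a
symplectic form on $Z$ which is positive on the leaves and on the
fibers of $E$.

The leaves through $\D$ are copies of $\S=\S'\cup\S''$, and they fill a
product $\S\x\D$. We take for $S_0$ an interior fiber of $E$. It is a
transversal, and it meets $\S\x\D$ in $\{z\}\x\D$ for some $z\in\S'$.

\section{The fundamental group of the model} \label{sec:group}

\begin{proof}[Proof of proposition \ref{prop:model}]
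Let $Z^o$ be obtained by removing $\S\x\operatorname{int}\D$ and the
fibers of $E$ over a small open disc around $z$. Put $G=\pi_1(Z^o)$,
 $$
 S^o=S-\operatorname{int}\D,\qquad B^o=B_0-\operatorname{int}\D,
 $$
and take a base point on $\bd\D\subset S^o$. We let $\S^o$ be the leaf
of $Z^o$ through it. We claim that $\pi_1(S^o)\to G$ is trivial. Let
$\mathcal N$ be its kernel.

Conjugation by a loop of $\S'\cap\S^o$ acts on $\pi_1(S^o)$ as the
holonomy of $E$ along that loop. Therefore $\mathcal N$ is invariant
under $\Mod(S^o)$.

The part of $V$ over $B^o$ is $B^o\x S^1$, with $\Theta$ as second
coordinate. Let $s$ be the class of the circle factor. For $j=1,3$,
choose an arc in $B^o$ from the base point to the circle $\{p=5\}$ of
$D_j$, the two arcs being embedded and otherwise disjoint. Let
$\ell_j\in\pi_1(S^o)$ be the loop that follows the arc, runs once
around the circle, and returns. By \eqref{eqn:theta}, the loop
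$\{m=0,\ \psi=0,\ p=5\}$ over $D_j$ represents $\ell_js^{-1}$. This
loop can be pushed in $W$ to the level $m=4$, where it bounds the disc
$\{m=4,\ \psi=0,\ p\leq5\}$. Thus
\begin{equation}
 \ell_1=s=\ell_3 \quad\text{in } G. \label{eqn:relation}
\end{equation}

Choose a simple closed curve $c\subset S^o$ which runs once through the
first handle, crosses $\ell_1$ once and misses $\ell_3$. The subgroup
$\mathcal N$ contains $\ell_3\ell_1^{-1}$ and its image
$\ell_3\,t_c(\ell_1)^{-1}$ under $t_c$. So it contains
$\ell_1^{-1}t_c(\ell_1)$, and by \eqref{eqn:twist} it contains $c$. The
curve $c$ is non-separating. The group $\Mod(S^o)$ acts transitively on
non-separating curves, and these normally generate $\pi_1(S^o)$. Hence
$\mathcal N=\pi_1(S^o)$, as claimed. In particular $s=1$ in $G$.

The fundamental group of $E\cap Z^o$ is generated by loops in $S^o$ and
in $\S'\cap\S^o$. That of $W\cap Z^o$ is generated by loops in $\S''$,
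lifts of loops in $B-\operatorname{int}\D$, and one loop through each
handle. The last two kinds can be chosen in $S^o$. Since $V\cap Z^o$ is
connected, van Kampen's theorem and the claim give (i).

Finally, take a loop in $B^o$ whose monodromy is $t_r$. Its lift to
$S^o$ acts on $\pi_1(\S'')$ as $t_r$, up to conjugation by a power of
$s$. Both the lift and $s$ are trivial in $G$. So $t_r(w)=w$ in $G$ for
all $w\in\pi_1(\S'')$, and $r=1$ in $G$ by \eqref{eqn:twist}. This
proves (ii).
\end{proof}

We can now produce the substitute for the rational elliptic surface.

\begin{proposition} \label{prop:block}
 There are closed symplectic $4$-manifolds $K$ with a regular
 symplectic foliation and a transversal $T$, of arbitrarily large
 genus, such that $K-T$ is simply connected.
\end{proposition}

\begin{proof}
Let $g$ be the genus of $\S$ and let $n\geq2g$. Choose diffeomorphisms
$f_1,\ldots,f_n$ of $\S$, equal to the identity on $\S-\S^o$, such that
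the curves $f_j(r)$ include a standard system
$a_1,b_1,\ldots,a_g,b_g$ of $\S^o$. Let $K$ be the sum of $n$ copies of
$Z$ along $\S$, formed with the maps $f_j$. The $n$ punctured copies of
$S_0$ and $\{z\}\x P$ form a closed surface $T$ of genus $n\,g(S)$.
Moving $z$ gives a disjoint parallel copy, so its normal bundle is
trivial. By lemma \ref{lem:sum}, $T$ is a transversal.

The complement of a neighborhood of $T$ is the union of $\S^o\x P$ and
$n$ copies of $Z^o$. The group $\pi_1(P)$ is generated by boundary
circles, and these lie in the copies of $Z^o$. So by proposition
\ref{prop:model}(i), $\pi_1(K-T)$ is a quotient of $\pi_1(\S^o)$. All
the curves $f_j(r)$ are trivial in this quotient. Hence it is the
trivial group.
\end{proof}

\section{Construction of regular symplectic foliations}
\label{sec:existence}

The manifold $M$ of theorem \ref{thm:main} will be the sum of $K$ with
a surface bundle that maps onto $X$. We obtain the bundle from the
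following result of Etnyre and Fuller, in the form recalled in
\cite[section 4]{Ba06}.

\begin{theorem}[\cite{EF06}] \label{thm:achiral}
 Every closed connected oriented smooth $4$-manifold is a union
 $X_0\cup(S^1\x D^3)$, where $X_0\to S^2$ is an achiral Lefschetz
 fibration whose fiber $F$ has connected boundary, and $\bd X_0=\bd
 F\x S^2$ is identified with $S^1\x\bd D^3$.
\end{theorem}

After a stabilization, $F$ has positive genus.

\begin{proposition} \label{prop:bundle}
 Let $X$ be a closed connected oriented smooth $4$-manifold. There are
 a bundle $E_X\to B_X$ of closed surfaces $\S_X$ of positive genus, a
 section $\s_X$ of square zero, and a map $f:E_X\to X$ of degree one,
 constant near $\s_X$, such that
 \begin{enumerate}
 \item the induced homomorphism $\rho:\pi_1(\S_X)\to\pi_1(X)$ is
 surjective;
 \item $\ker\rho$ lies in the normal subgroup generated by the
 elements $w^{-1}\varphi(w)$, where $w\in\pi_1(\S_X)$ and $\varphi$
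 runs over the monodromy group.
 \end{enumerate}
 Here the base point is on $\s_X$. The base $B_X$ can be any closed
 surface of large enough genus. The same statement holds with a
 Lefschetz fibration in place of the bundle, having exactly one
 critical point, with non-separating vanishing cycle.
\end{proposition}

\begin{proof}
Write $X$ as in theorem \ref{thm:achiral}, and identify $F$ with the
fiber over a regular value $t_0$. Then $\pi_1(X)=\pi_1(X_0)$ is the
quotient of $\pi_1(F)$ by the vanishing cycles.

Choose disjoint arcs which cut $F$ into a disc. Let $F'$ be a mirror
copy of $F$ in which a small disc, disjoint from the arcs, has been
replaced by a surface $\S_0$ of genus three. Put $\S_X=F\cup F'$ and
$E'=X_0\cup(F'\x S^2)$. This is an achiral Lefschetz fibration over
$S^2$ with closed fibers.

We define $f':E'\to X$ to be the identity on $X_0$. On a collar of $\bd
F'\x S^2$ we use a homotopy, inside $S^1\x D^3$, from the inclusion of
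$S^1\x S^2$ to its projection on $S^1\x\{t_0\}$. On the rest of $F'\x
S^2$ we project to $F'$, collapse $\S_0$, and fold onto $F$. A generic
point of $X_0$ has a single preimage, so $f'$ has degree one. The
homomorphism $\rho$ induced on $\pi_1(\S_X)$ is surjective. Its kernel
is normally generated by $\pi_1(\S_0)$ and by a finite list of simple
closed curves disjoint from $\S_0$, namely the vanishing cycles and the
doubles of the arcs.

For each curve $a$ in the list, join $a$ to $\bd\S_0$ by an arc which
meets $a\cup\S_0$ only at its ends. Let $R_a$ be a regular neighborhood
of the union of $a$, the arc and $\S_0$. It has genus three, its
fundamental group is freely generated by $a$ and a basis of
$\pi_1(\S_0)$, and $\rho$ is trivial on it. We choose a point $z\in F'$
outside the collar and outside all the $R_a$, and set $\s_X=\{z\}\x
S^2$. The map $f'$ is constant on $\s_X$.

Choose disjoint discs $D_a\subset S^2-\{t_0\}$, one for each curve in
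the list. If $a$ is a vanishing cycle, $D_a$ contains the corresponding
critical value, and otherwise it contains none. Over $D_a$ the
fibration is the union of a product $(\S_X-R_a)\x D_a$ and a piece $E_a$
with fiber $R_a$. This piece is $R_a\x D_a$, with a $2$-handle attached
along $a$ in the first case. In both cases it is homotopy equivalent to
a graph, and $f'$ is trivial on its fundamental group. So after a
homotopy we may assume that $f'$ is constant on each $E_a$ and near
$\s_X$.

The monodromy of $E_a$ along $\bd D_a$ is $t_a^{\pm1}$ or the identity.
As $\Mod(R_a)$ is perfect and finitely generated, there is an
$R_a$-bundle $E_a'$ over a surface $B_a$ with one boundary component,
which has the same boundary monodromy and whose monodromy group is all
of $\Mod(R_a)$. Replace the part of $E'$ over $D_a$ by
 $$
 E_a'\cup\big((\S_X-R_a)\x B_a\big).
 $$
Doing this for all $a$ gives a surface bundle $E_X\to B_X$, and the
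section extends to it. We define $f$ to be constant on $E_a'$. On
$(\S_X-R_a)\x B_a$ we pinch $B_a$ onto $D_a$ and then apply $f'$.
Elsewhere we put $f=f'$. The maps $f$ and $f'$ factor through the space
obtained from $E'$ by collapsing each $E_a$ to a point, and there the
two fundamental classes have the same image. So $f$ has degree one.

By \eqref{eqn:twist}, the normal subgroup in (ii) contains every
non-separating simple closed curve of $R_a$. These curves normally
generate $\pi_1(R_a)$, because they include a standard system of $\S_0$
and the band sum of $a$ with one of its members. This proves (ii).

The genus of any $B_a$ can be increased by adding handles with trivial
monodromy. For the last assertion, choose one of the $E_a'$ to be a
Lefschetz fibration with a single critical point, whose vanishing cycle
is a non-separating curve of $\S_0$. This is possible because
$\Mod(R_a)$ is perfect, and it does not affect the rest of the argument.
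\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Choose $(K,T)$ as in proposition \ref{prop:block} and $E_X\to B_X$ as
in proposition \ref{prop:bundle}, with $g(T)=g(B_X)$. The class dual to
$\s_X$ is positive on the fiber. So by lemma \ref{lem:thurston}, $E_X$
has a symplectic form for which the fibers are a regular symplectic
foliation and $\s_X$ is a transversal. Let $M$ be the sum of $E_X$ and
$K$ along $\s_X$ and $T$. By lemma \ref{lem:sum} it is symplectic and
has a regular symplectic foliation. The leaves which meet the part
coming from $E_X$ contain a punctured copy of $\S_X$, so they have
positive genus.

Extend $f$ by a constant to a map $f:M\to X$, which again has degree
one. Since $K-T$ is simply connected, $\pi_1(M)$ is the quotient of
$\pi_1(E_X-\s_X)$ by the meridian of $\s_X$ and the loops in a parallel
copy of $\s_X$. So there is a surjection $\pi_1(\S_X)\to\pi_1(M)$ which
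kills all the elements $w^{-1}\varphi(w)$. By proposition
\ref{prop:bundle}(ii) it kills $\ker\rho$. Its composition with $f_*$
is the surjection $\rho$. Hence $f_*$ is an isomorphism.
\end{proof}

\begin{remark} \label{rem:transverse}
 In \cite{CMP01} a foliation is given by a $1$-form $\alpha$ with
 values in a complex line bundle, subject to $\alpha\wedge d\alpha=0$,
 up to real automorphisms of the bundle. With complex coefficients
 this equation says more than the integrability of $\ker\alpha$: it
 makes the foliation transversely holomorphic. Our foliations are not
 transversely holomorphic, since they have non-trivial holonomy germs
 which are the identity on an open set. We do not know whether theorem
 \ref{thm:main} holds under this stronger condition.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Prescribed fundamental groups}

\begin{corollary} \label{cor:groups}
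 For every finitely presented group $G$ and every $n\geq2$ there is a
 closed symplectic $2n$-manifold with fundamental group $G$ which has
 a regular symplectic foliation. For $G=1$ and $n=2$ the foliation can
 be chosen not to be a fibration, and with leaves that are not
 $\pi_1$-injective.
\end{corollary}

\begin{proof}
Apply theorem \ref{thm:main} to a $4$-manifold $X$ with fundamental
group $G$. Then multiply $M$ and its leaves by $\CP^{n-2}$. If a closed
simply connected $4$-manifold fibers over a surface, the homotopy
sequence shows that the fibers are spheres. Our foliation has leaves of
positive genus, and this gives both of the last claims.
\end{proof}

\subsection{Application to taut foliations}

Singular points give a way of taking connected sums.

\begin{definition}
 A nodal foliation on a closed oriented $4$-manifold is a foliation by
 oriented surfaces of the complement of a finite set of points, called
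 nodes, together with a closed $2$-form $\Omega$ positive on the
 leaves. We require that the nodes have disjoint neighborhoods in
 which the foliation is given by a Lefschetz fibration over a disc,
 with fiber a one-holed torus and with the node as its only critical
 point. The vanishing cycle must be non-separating, and $\Omega$ must
 tame the complex structure of the Lefschetz chart at the node.
\end{definition}

\begin{lemma} \label{lem:tree}
 Consider finitely many manifolds with nodal foliations. Suppose that
 all their nodes are matched in pairs, and that the graph with the
 manifolds as vertices and the pairs as edges is a tree. Then their
 connected sum along the tree, with the orientations alternating along
 the edges, admits a taut foliation.
\end{lemma}

\begin{proof}
We first make the foliation transverse to a small sphere around each
node. Let $t$ be the coordinate on the base disc, so that $t=xy$ in a
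chart $\{|x|,|y|\leq1\}$. After shrinking the disc, the rest of the
Lefschetz neighborhood is the product of the disc with a pair of pants.
Near its first two boundary circles we have the coordinates $(x,t)$ and
$(y,t)$. On the pair of pants choose a closed $1$-form $\eta$ which
equals $d\arg x$, $-d\arg y$ and $0$ near the three boundary circles.
It exists because the periods add up to zero.

Let $\delta=\delta(|t|)\geq0$ be a function which equals a constant
$\delta_0>0$ near $t=0$ and vanishes near the boundary of the disc. On
the product we replace the foliation by the kernel of
 $$
 dt-2\delta\,t\,\eta,
 $$
which is integrable since $\eta$ is closed. In the chart we replace it
by the span of the real vector fields
 $$
 u=(x,-y),\qquad v=(ix,-iy)+\delta\cdot(x,y).
 $$
These commute, and they are independent away from the origin. The two
definitions match, because $dt(u)=0$ and $dt(v)=2\delta t$. If $\delta$
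is small, $\Omega$ is positive on the new leaves. Near the node this
follows from the taming condition, and elsewhere from compactness. We
use the same $\delta_0$ at all the nodes.

On a small ball $v$ is linear, and its flow $\Phi_s$ multiplies the
norm by $e^{\delta_0s}$. The flow identifies the punctured ball with
$S^3\x(-\infty,0]$. The oriented foliation is then spanned by $\bd_s=v$
and by a vector field $w$ on $S^3$, which is the same for all the
nodes. The form
 $$
 \beta=\int_{-\infty}^0\Phi_s^*(\iota_v\Omega)\,ds
 $$
satisfies $d\beta=\Omega$ and $\beta(v)=0$. So we can regard it as a
family $\beta_s$ of $1$-forms on $S^3$, and we have
 $$
 \beta_s(w)>0,\qquad \bd_s\beta_s(w)=\Omega(\bd_s,w)>0.
 $$

Take a matched pair of nodes, with families $\beta_s$ and $\beta'_s$.
Remove the balls $\{s<-1\}$ and identify the two boundary spheres. This
gives a neck $S^3\x[-1,1]$, with coordinate $\nu$ equal to $s+1$ on the
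first side and to $-s-1$ on the second. It is foliated by the span of
$\bd_\nu$ and $w$. On the second side we reverse the orientations of
the manifold and of the leaves, and we change the sign of the $2$-form.
These reversals are consistent because the graph is a tree.

Let $\chi(\nu)$ be non-decreasing, equal to $0$ near $-1$ and to $1$
near $1$. On the neck consider the $1$-form
 $$
 \lambda=\chi\,\beta_{\nu-1}-(1-\chi)\,\beta'_{-\nu-1}.
 $$
Its differential agrees with the given $2$-forms near both ends. The
inequalities above give $d\lambda(\bd_\nu,w)=\bd_\nu\lambda(w)>0$. Doing
this for every pair, we obtain a foliation with no singular points and
a closed $2$-form which is positive on it.
\end{proof}

We also need a theorem of Kreck \cite{Kre99}, in the form given in
\cite{KPT22}. If a map of degree one between closed connected oriented
smooth $4$-manifolds induces an isomorphism of fundamental groups, then
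the two manifolds become diffeomorphic after connected sum with
suitable numbers of copies of $\CP^2$ and $\bCP^2$.

\begin{proof}[Proof of theorem \ref{thm:taut}]
Repeat the proof of theorem \ref{thm:main} using the Lefschetz
fibration of proposition \ref{prop:bundle}. By \cite[theorem
10.2.18]{GS99} and its proof, this fibration has a symplectic form
which is positive on the fibers and on the section, and which tames the
Lefschetz chart. The sum with $K$ takes place near the section, away
from the node. We get a manifold $M_X$ with a nodal foliation having
exactly one node, and a map $M_X\to X$ of degree one which is an
isomorphism on $\pi_1$. Write $L=M_{S^4}$ and $C=\CP^2\#\bCP^2$.

By Kreck's theorem there is an $n$ such that $L\#nC$ is a connected sum
of projective planes, and $M_X\#nC$ is the connected sum of $X$ with
projective planes. Comparing $b^+$ and $b^-$ shows that $L\#nC$ has at
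least $n$ summands of each orientation. The same is then true of
$\bar L\#nC$.

Choose $d\geq3$ with $d^2\geq n$. A generic pencil of plane curves of
degree $d$ gives a Lefschetz fibration on $Q=\CP^2\#d^2\bCP^2$. It has
$e=3(d-1)^2$ singular fibers, all irreducible, and together with a
K\"ahler form it defines a nodal foliation. Match the node of $M_X$ with
a node of one copy of $Q$. Match another node of that copy with a node
of a second copy of $Q$. Match each remaining node with the node of a
new copy of $L$. By lemma \ref{lem:tree}, the manifold
 $$
 M_X\,\#\,\bar Q\,\#\,Q\,\#\,(e-2)L\,\#\,(e-1)\bar L
 $$
has a taut foliation.

Now $\bar Q\#Q=(d^2+1)C$ contains $nC$ as a summand. We use it to turn
the copies of $L$ and $\bar L$, one at a time, into sums of projective
planes. After each step a summand $nC$ is still available. Finally we
use it once more on $M_X$. The manifold is therefore diffeomorphic to
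$X\,\#\,a\CP^2\,\#\,b\bCP^2$ for some $a$ and $b$.
\end{proof}

For $X=S^4$ we obtain taut foliations on connected sums of projective
planes. These manifolds are simply connected and have metrics of
positive scalar curvature. In dimension three, either property excludes
a taut foliation by non-spherical leaves.

\end{document}
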